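\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\NT}{\mathrm{NT}}
\newcommand{\pair}[2]{\langle #1,#2 \rangle}
\newcommand{\pairing}{\langle\ ,\ \rangle}
\DeclareMathOperator{\Fil}{Fil}
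\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\renewcommand{\labelenumi}{\textnormal{(\alph{enumi})}}

\begin{document}

\title[Non-degeneracy of heights in characteristic $p$]{Non-degeneracy of
canonical heights in characteristic~$p$ at every place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $v$ be a place of a global function field $K$ of characteristic~$p$.
For an abelian variety over $K$ with arbitrary reduction at~$v$, and more
generally for a pure overconvergent $F$-isocrystal of weight~$-1$, we
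construct $v$-adic height pairings with values in a field of $p$-adic
periods. At an ordinary place, one of them is the logarithm of the
Mazur-Tate pairing studied by Papanikolas. We prove the analogue of
Schneider's conjecture: on every abelian variety, each of these pairings
has non-zero determinant. For irreducible symplectic isocrystals, the
heights of a basis of the Selmer group are algebraically independent. We
also prove that no abelian variety has a non-torsion universal norm from a
Carlitz cyclotomic tower.
\end{abstract}

\maketitle

\section{Introduction}

Schneider~\cite{Sch85} conjectured that the cyclotomic $p$-adic height on
an abelian variety over a number field, ordinary above $p$, has non-zero
determinant. The purpose of this paper is to prove the analogous statement
in characteristic~$p$, with no assumption on the reduction, and to extend
it to Selmer groups of isocrystals.

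The following notation is used throughout. The prime $p$ is arbitrary, $C$
is a smooth projective geometrically connected curve over $\FF_q$, and
$K=\FF_q(C)$. For a place $w$ of $K$ we write $K_w$, $\OO_w$ and $q_w$ for
the completion, its valuation ring and the order of its residue field. We
put $\QQ_q=W(\FF_q)[1/p]$ and $k=\FF_q(T)$. We fix a place $v$ of $K$ and a
divisor $\fd=\sum d_w w$ of non-zero degree, which plays the part of the
places at infinity.

Papanikolas~\cite{Pap00} constructed a pairing $\pairing_v$, with values in
the multiplicative group $\CC_v^\times$ of a complete field of
characteristic $p$, on elliptic curves with ordinary reduction. He proved
that its kernel on $E(K)\otimes\ZZ_p$ is torsion when $E$ is defined over
$k$, the Galois action on the \'etale Tate module is surjective, and several
conditions hold at $v$ and~$\infty$. He also observed that one really wants
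a non-zero determinant, and that this is hard even to formulate for a
pairing with multiplicative values. In~\cite{Pap02} he related such pairings
to universal norms and found conditions under which these vanish on
elliptic curves.

The logarithm of the Teichm\"uller lift, $f\mapsto\log[f]$, embeds
$K_v^\times$ modulo torsion in a field $\BB$ of characteristic zero, where
determinants make sense. This field is also large enough to receive heights
at non-ordinary places, where the Mazur-Tate sigma function is not
available. Let $\sM$ be an overconvergent $F$-isocrystal which is pure of
weight $-1$, and let $S(\sM)$ be its Selmer group. In Section~\ref{sec:can}
we construct pairings
$$
  \pairing_\Sigma\colon S(\sM)\times S(\sM^*)\to\BB .
$$
As in the theories of Zarhin~\cite{Zar90} and Nekov\'a\v r~\cite{Nek93} over
number fields, which we imitate, they depend on a splitting $\Sigma$ of a
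filtration at~$v$. The role of the Hodge filtration is taken by de~Jong's
reverse slope filtration~\cite{dJ98}. In Section~\ref{sec:ab} we show that
for an abelian variety with ordinary reduction, the natural splitting gives
the logarithm of the Mazur-Tate pairing. Our main results are these.
\begin{enumerate}
\item For every abelian variety, every place $v$ and every splitting
$\Sigma$, the determinant of $\pairing_\Sigma$ on the Mordell-Weil group is
non-zero (Corollary~\ref{cor:ab}).
\item If $\sM$ is absolutely irreducible and symplectic, and
$x_1,\dots,x_r$ is a basis of $S(\sM)$, then the heights
$\pair{x_i}{x_j}_\Sigma$ with $i\le j$ are algebraically independent, and
the determinant is non-zero (Theorem~\ref{thm:main}).
\item For every abelian variety $A/K$ and every place $v$, a universal norm
in $A(K)\otimes\ZZ_p$ from the Carlitz-Hayes tower at $v$ is torsion
(Theorem~\ref{thm:norm}).
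\end{enumerate}
Statement (b) uses neither the finiteness of a Tate-Shafarevich group nor
any positivity. It therefore applies to classes of cycles of higher
codimension, for which non-degeneracy of the classical height is not known.

All three results rest on Theorem~\ref{thm:period}, which says that the
algebraic relations among the periods at the single place $v$ are preserved
by the global monodromy group. Its proof uses a device of
de~Jong~\cite[\S8]{dJ98}. The theorem is a relative of Tsuzuki's minimal
slope theorem~\cite{Tsu23} and of D'Addezio's parabolicity
theorem~\cite{DA23}. At points where the Newton polygon does not jump, it is
close to the local monodromy theorem of D'Addezio and
van~Hoften~\cite{DvH}. Here $v$ may be a supersingular or a bad place. The
idea of deducing non-degeneracy from that of the N\'eron-Tate height comes
from~\cite{Pap00}.

We prove nothing about number fields, and we do not relate the heights at
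non-ordinary places to $L$-functions.

\section{Isocrystals over global function fields}\label{sec:iso}

By an \emph{$F$-isocrystal} we mean an overconvergent $F$-isocrystal, for
the $p$-th power Frobenius $\varphi$, on a dense open set $U\subset C$. The
Tate twist $\one(1)$ of the unit object has slope $-1$ and weight $-2$, and
$\sM^*=\sM^\vee(1)$. An $F$-isocrystal is \emph{semistable} if its local
monodromy is unipotent at every place. This can always be achieved by a
finite separable extension of $K$~\cite{Ked03}. Until the end of
Section~\ref{sec:nondeg} we suppose that such an extension has been made
and that $v$ has degree one.

We choose a uniformizer $t\in K$ at $v$ as follows. Start with any
uniformizer $t_0$. Take a finite set of places containing $C\setminus U$,
the support of $\fd$, the ramification points of $t_0$, and the points where
the Newton polygon of the given $F$-isocrystal jumps. Let $g$ be a
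non-constant polynomial with $g(0)\ne0$ which vanishes at the finite
non-zero values of $t_0$ on this set. Then
$$
  t=t_0+\bigl(t_0/g(t_0)\bigr)^p
$$
maps the set into $\{0,\infty\}$ and is \'etale over $\Gm$. We replace $U$
by $t^{-1}(\Gm)$. Thus $U\to\Gm$ is finite \'etale and the Newton polygon is
constant on~$U$.

Let $R=\QQ_q\langle t^{\pm1}\rangle^\dagger$, with $\varphi(t)=t^p$, and let
$R_U$ be the finite \'etale $R$-algebra lifting $U$. An $F$-isocrystal $\sV$
is a finite projective $R_U$-module with a connection $\nabla$ and a
Frobenius. We write $H^i(\sV)$ for the cohomology of~$\nabla$.

Let $F$ be the completed perfection of $K_v$. Identifying $t$ with its
Teichm\"uller lift, we write the elements of $\widetilde\sE=W(F)[1/p]$ as
series
$$
  \sum_{i\in\ZZ[1/p]}a_it^i,\qquad a_i\in\QQ_q .
$$
The extended Robba ring $\widetilde\sR$ consists of all series of this shape
with $|a_i|\rho^i\to0$ for every $\rho<1$ close to $1$. Those with bounded
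coefficients form the overconvergent subfield $\widetilde\sE^\dagger$ of
$\widetilde\sE$. Allowing only integer exponents gives the usual rings
$\sE$, $\sR$ and $\sE^\dagger$. Grouping the exponents modulo $\ZZ$, we write
\begin{equation}\label{eqn:c}
  f=\sum_{\alpha\in\ZZ[1/p]\cap[0,1)}c_\alpha(f)\,t^\alpha .
\end{equation}
The maps $c_\alpha$ send each ring with a tilde to the corresponding ring
without one. They are linear over the latter, and they are jointly
injective. Our field of periods is
$$
  \BB=\operatorname{Frac}\bigl(\widetilde\sR[\log t]
  \otimes_{\QQ_q}\Qpb\bigr),
$$
where $\log t$ is an indeterminate. The ring in parentheses is a domain
because Gauss norms are multiplicative.

Two structures are attached to $\sV$ at $v$. The first is the space of
horizontal sections
$$
  D_v(\sV)=\bigl(\sV\otimes_{R_U}\sR[\log t]\bigr)^{\nabla=0}.
$$
It carries $\varphi$ and $N=-\partial/\partial\log t$, with
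$N\varphi=p\varphi N$, and by semistability it spans
$\sV\otimes\sR[\log t]$. We define $D_w(\sV)$ in the same way at any place
$w$. We write $D_w[\gamma]$ for the generalized $\gamma$-eigenspace of the
linear $q_w$-power Frobenius~$\Phi$.

The second is the sum $\Fil^c\sV$ of the isoclinic components of
$\sV\otimes\widetilde\sE$ of slope at least $c$. By a theorem of de~Jong
(\cite[Prop.~5.5]{dJ98}, \cite[Prop.~2.1]{Ked04}), valid for every
$\varphi$-module over $\sE^\dagger$, this subspace is defined by
overconvergent Witt vectors over an algebraic closure of $F$. As it is also
defined over $\widetilde\sE$, it is defined over $\widetilde\sE^\dagger$. We
may therefore regard it as a subspace
$$
  \Fil^c\sV\subset D_v(\sV)\otimes\BB .
$$
This \emph{reverse slope filtration} is exact in $\sV$ and compatible with
tensor products. Both structures depend only on the
$(\varphi,\nabla)$-module $\sV\otimes\sE^\dagger$.

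Each $D_w$ is a fiber functor on the Tannakian category of modules with
connection generated by $\sV$. Its automorphism group, which we take over
$\Qpb$, is the \emph{monodromy group} $G(\sV)$. The Lie algebra of $G(\sV)$
contains the operator $N$ at $w$. We call $\sV$ \emph{absolutely
irreducible} if $G(\sV)$ acts irreducibly.

Now let $\sM$ be pure of weight $-1$. We need two facts. First, $\sM$ is
semisimple as a module with connection~\cite[Thm.~4.3.1]{AC18}, so $G(\sM)$
is reductive. Second, the $i$-th graded piece of the monodromy filtration on
$D_w(\sM)$ is pure of weight $i-1$~\cite[\S10]{Cre98}. In particular,
\begin{equation}\label{eqn:wm}
  N\colon D_w(\sM)[1]\to D_w(\sM)[q_w^{-1}]\quad\text{is bijective.}
\end{equation}

\section{The position of the slope filtration}\label{sec:period}

The subspace $\Fil^c\sV$ is a $\BB$-valued point of a Grassmannian of
$D_v(\sV)$. Its definition is local, but the relations which it satisfies
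are global.

\begin{thm}\label{thm:period}
Let $\sV$ be a semistable $F$-isocrystal. The Zariski closure over $\Qpb$ of
the point $\Fil^c\sV$ is stable under $G(\sV)$.
\end{thm}

We first treat linear relations.

\begin{lem}\label{lem:hull}
There is a submodule $\sV'\subset\sV$, stable under $\nabla$, such that a
linear form on $D_v(\sV)$ vanishes on $\Fil^c\sV$ if and only if it vanishes
on $D_v(\sV')$.
\end{lem}

\begin{proof}
We regard $\sV$ as a free module over the principal ideal domain $R$. Put
$\widehat R=\QQ_q\langle t^{\pm1}\rangle$ and
$\widetilde R=W(\FF_q[t^{\pm1/p^\infty}])[1/p]$. Formula (\ref{eqn:c})
defines maps $c_\alpha\colon\widetilde R\to\widehat R$. The module
$\sV\otimes_R\widetilde R$ is the pull-back of $\sV$ to the perfection of
$U$. Since the Newton polygon is constant, it is a direct sum of isoclinic
parts~\cite[\S\S2.5--2.6]{Kat79}. Let $\widetilde V$ be the sum of those of
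slope at least $c$, and let
$$
  H\subset\sV\otimes_R\operatorname{Frac}\widehat R
$$
be the span of all $c_\alpha(x)$ with $x\in\widetilde V$. Like
$\widetilde V$, it is stable under $R_U$.

We claim that $H$ is spanned by $H_0=H\cap\sV$. For $a\in\{0,\infty\}$, let
$\sE_a$, $\widetilde\sE_a$, and so on, be the rings of
Section~\ref{sec:iso} at the point $t=a$ of the projective line. A linear
form over $\sE_a$ kills a vector $x$ over $\widetilde\sE_a$ exactly when it
kills every $c_\alpha(x)$. Hence $H\otimes\sE_a$ is spanned by the
$c_\alpha(x)$, where $x$ runs through any spanning set of
$\widetilde V\otimes\widetilde\sE_a$. By de~Jong's theorem there is such a
set defined over $\widetilde\sE_a^\dagger$. So $H\otimes\sE_a$ is defined
over~$\sE_a^\dagger$.

Let $f$ be an entry of the reduced echelon basis of $H$. Then $f$ lies in
$\operatorname{Frac}\widehat R$, in $\sE_0^\dagger$ and in
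$\sE_\infty^\dagger$. By Weierstrass preparation, $gf\in\widehat R$ for some
non-zero polynomial $g$. Both tails of the Laurent series $gf$ are
overconvergent, so $gf\in R$. This proves the claim.

Let $\sV'$ be the smallest $\nabla$-stable $R_U$-submodule containing $H_0$.
The place $v$ corresponds to a factor $\sE^\dagger$ of
$R_U\otimes_R\sE_0^\dagger$. Projecting to this factor, we see that
$H_0\otimes_{R_U}\sE^\dagger$ is spanned by the $c_\alpha(x)$, for $x$ in a
basis of $\Fil^c\sV$ over $\widetilde\sE^\dagger$. A linear form $\mu$ on
$D_v(\sV)$ is the same as a horizontal linear form
$\sV\to\sR[\log t]$. It commutes with the $c_\alpha$, extended linearly in
$\log t$. Thus $\mu$ kills $\Fil^c\sV$ if and only if it kills $H_0$. Since
$\mu$ is horizontal, this happens if and only if it kills $\sV'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:period}]
Let $n=\dim\Fil^c\sV$ and let $\pi$ span $\bigwedge^n\Fil^c\sV$. For each
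$d\ge1$, the largest slope of $\Sym^d\bigwedge^n\sV$ has multiplicity one,
and the corresponding step of the filtration is spanned by $\pi^d$. By
Lemma~\ref{lem:hull}, the forms of degree $d$ over $\QQ_q$ which vanish at
$\pi$ are the annihilator of a subobject. They therefore span a
$G(\sV)$-stable space. The coordinates of $\pi$ may be taken in
$\widetilde\sR[\log t]$, so these forms span all the relations of degree $d$
over~$\Qpb$.
\end{proof}

\section{Canonical heights}\label{sec:can}

Let $\sM$ be pure of weight $-1$. Its \emph{Selmer group} is the
finite-dimensional $\QQ_p$-vector space
$$
  S(\sM)=\Ext^1(\one,\sM)=H^1(\sM)^{\varphi=1}.
$$
The second equality holds for every $F$-isocrystal of negative weights,
because $\varphi-1$ is then bijective on $H^0$. When $\sM$ is the cohomology
$H^{2i-1}(i)$ of a smooth projective family over $U$, this group receives
the Abel-Jacobi classes of cycles of codimension~$i$.

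Let $X\to S(\sM)$ and $Y\to S(\sM^*)$ be linear maps from finite-dimensional
$\QQ_p$-vector spaces. We use the letters $X$ and $Y$ also for their
extensions of scalars. A \emph{mixed extension} is an $F$-isocrystal $\sN$
with a filtration
$$
  Y^\vee(1)\subset\sN'\subset\sN,
$$
such that $\sN/Y^\vee(1)$ is the given extension of $X$ by $\sM$, and
$(\sN')^*$ is the given extension of $Y$ by $\sM^*$. It is semistable, and
its Newton polygon is constant wherever that of $\sM$ is.

\begin{lem}\label{lem:split}
At each place $w$ there is a unique $\varphi$-stable splitting
$$
  D_w(\sN)=X\oplus D_w(\sM)\oplus Y^\vee
$$
in which $N=N_\sM+\lambda_w$, where $N_\sM$ is the operator of $D_w(\sM)$ and
$\lambda_w\in\Hom(X,Y^\vee)$. The map $\lambda_w$ is defined over $\QQ_p$.
\end{lem}

\begin{proof}
Write $D=D_w(\sN)$ and $D'=D_w(\sN')$. The lift of $X$ must be
$\{x\in D[1]: Nx\in Y^\vee\}$. The lift of $D_w(\sM)$ must be the sum of
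$N(D'[1])$ and the spaces $D'[\gamma]$ with $\gamma\ne q_w^{-1}$. By
(\ref{eqn:wm}) these subspaces are indeed lifts, and they have the required
properties. The last assertion follows from $N\varphi=p\varphi N$.
\end{proof}

We call $\sN$ \emph{normalized} if there is a map $\lambda$ such that
$\lambda_w=d_w\lambda$ for all~$w$.

\begin{prop}\label{prop:exist}
There is a unique normalized mixed extension. Moreover, the pairing
$$
  \pair{x}{y}_{\deg}=\sum_w\deg(w)\,\lambda_w(x)(y)
$$
is the same for all mixed extensions, normalized or not.
\end{prop}

\begin{proof}
The extension $\sN'$ is given. A mixed extension is a lift of
$X\to H^1(\sM)^{\varphi=1}$ to $H^1(\sN')^{\varphi=1}$. Since $U$ is affine
and $H^0(\sM)$ has weight $-1$, the generalized $1$-eigenspaces of the
$q$-power Frobenius form an exact sequence
$$
  0\to H^1(Y^\vee(1))[1]\to H^1(\sN')[1]\to H^1(\sM)[1]\to0 .
$$
Put $I=\bigoplus_{w\notin U}\QQ_{q_w}$, and let $I^0$ be the kernel of the
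trace $I\to\QQ_q$. Since $H^1(C)$ has weight one, residues identify the first
term of the sequence with $Y^\vee\otimes I^0$.

By Lemma~\ref{lem:split}, over the Robba ring at each $w$ there is a
retraction $\sN'\to Y^\vee(1)$ compatible with $\varphi$ and $\nabla$. So the
residue map extends to a $\varphi$-equivariant map
$H^1(\sN')\to Y^\vee\otimes I$, and this sends a mixed extension to
$(\lambda_w)_w$. We have $I=I^0\oplus\QQ_q\fd$. Hence the classes in
$H^1(\sN')[1]$ with residue in $Y^\vee\otimes\fd$ form a $\varphi$-stable
complement to the first term, which proves the first assertion. The second
holds because two lifts differ by a map with values in $Y^\vee\otimes I^0$.
\end{proof}

A \emph{splitting at $v$} is a subspace $\Sigma\subset D_v(\sM)\otimes\Qpb$
such that
$$
  D_v(\sM)\otimes\BB=(\Sigma\otimes\BB)\oplus\Fil^0\sM .
$$
Splittings form a dense open subset of a Grassmannian. Since $\one$ has slope
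$0$ and $\one(1)$ has slope $-1$, the subspace $\Fil^0\sN$ is complementary to
$(\Sigma\oplus Y^\vee)\otimes\BB$ in the decomposition of
Lemma~\ref{lem:split}. So for each $x\in X$ there is a unique vector
\begin{equation}\label{eqn:H}
  x+m+H_\Sigma(x)\in\Fil^0\sN,\qquad
  m\in\Sigma\otimes\BB,\quad H_\Sigma(x)\in Y^\vee\otimes\BB .
\end{equation}
Taking $X=S(\sM)$, $Y=S(\sM^*)$ and $\sN$ normalized, we define the
\emph{canonical height pairing} by
$$
  \pair{x}{y}_\Sigma=H_\Sigma(x)(y)\in\BB .
$$
It is $\QQ_p$-bilinear. By uniqueness in Proposition~\ref{prop:exist}, it may
be computed with any $X$ and $Y$ whose images contain $x$ and $y$.

Lemma~\ref{lem:split} and (\ref{eqn:H}) also make sense for a mixed extension
given only over $\sE^\dagger$. The basic example has $\sM=0$. Let
$f\in K_v^\times$, and let $\tilde f\in t^\ZZ\,W(\FF_q)[\![t]\!]^\times$ be a
lift. The \emph{Kummer extension} of $f$ has a basis $e_0,e_1$, where $e_1$
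is the standard basis of $\one(1)$ and
$$
  \nabla e_0=e_1\,d\log\tilde f,\qquad
  \varphi e_0=e_0+p^{-1}\log\bigl(\varphi(\tilde f)/\tilde f^p\bigr)e_1 .
$$
The vector $x=e_0-(\log\tilde f)e_1$ is horizontal and fixed by $\varphi$.
The line $\Fil^0$ is spanned by the $\varphi$-fixed vector
$e_0+\log([f]/\tilde f)e_1$. Therefore
\begin{equation}\label{eqn:kummer}
  \lambda_v=\ord_v(f),\qquad H_\Sigma=\log[f].
\end{equation}
Adding this extension to any mixed extension with $X=Y=\QQ_p$ adds these
quantities to its invariants. The map $f\mapsto\log[f]$ is a homomorphism
with kernel $\FF_q^\times$, and it is $\ZZ_p$-linear on $1$-units.

\begin{rmk}
Let $\Phi$ act $\Qpb$-linearly on $\BB$ by $t\mapsto t^q$. If $\Sigma$ is
stable under $\Phi$, then (\ref{eqn:H}) shows that every height $h$ satisfies
$\Phi h=qh$. When $N=0$ on $D_v(\sN)$, the height is thus a meromorphic
section of a line bundle on the Fargues-Fontaine curve of $F$~\cite{FF18}.
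The Taylor isomorphism of the connection respects horizontal sections and
slopes, so the heights do not depend on the choice of $t$. We will not use
these facts.
\end{rmk}

\section{The N\'eron-Tate and Mazur-Tate heights}\label{sec:ab}

Let $A/K$ be a semistable abelian variety. We write $\DD$ for the covariant
rational Dieudonn\'e module, normalized so that $\DD(\QQ_p/\ZZ_p)=\one$ and
$\DD(\mu_{p^\infty})=\one(1)$, with the sign chosen so that
$[\ZZ\to\Gm]$, $1\mapsto f$, gives the Kummer extension of $f$. We apply
$\DD$ to a $1$-motive through its $p$-divisible group, and we use three known
results.
\begin{enumerate}
\item A semi-abelian variety $J/K_w$ with semistable reduction is the rigid
analytic quotient of its Raynaud extension $J^\natural$ by a lattice. Here
$J^\natural$ is an extension of an abelian scheme by a torus over $\OO_w$,
with the same formal completion as the semi-abelian model of
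$J$~\cite{Ray94}.
\item The Dieudonn\'e module of a $p$-divisible group on a curve with
semistable reduction is overconvergent~\cite{Tri08}. By (a), this applies to
$1$-motives with abelian part $A$ and split lattice and torus.
\item A morphism over $\sE$ between $(\varphi,\nabla)$-modules over
$\sE^\dagger$ is defined over $\sE^\dagger$, and likewise
globally~\cite[Thms.~5.1 and~1.1]{Ked04}.
\end{enumerate}
We also recall that $N=0$ for a $p$-divisible group over $\OO_w$.

The $F$-isocrystal $\sM=\DD(A)$ is semistable and pure of weight $-1$, and
$\sM^*=\DD(A^\vee)$. The $1$-motives $[\ZZ\to A]$ and $[\ZZ\to A^\vee]$ give
homomorphisms $A(K)\to S(\sM)$ and $A^\vee(K)\to S(\sM^*)$, which we omit
from the notation.

Suppose that $P\in A(K)$ and $Q\in A^\vee(K)$ lie in the identity components
of the N\'eron models. The Poincar\'e biextension extends over these models
and pulls back under $(P,Q)$ to a line bundle $\sL$ on $C$. Up to a sign
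convention, $\deg\sL$ is the N\'eron-Tate pairing $\pair{P}{Q}_\NT$ relative
to $K$~\cite{MT83}. Let $J$ be the extension of $A$ by $\Gm$ defined by $Q$.
A non-zero rational section $s$ of $\sL$ is a lift of $P$ to $J(K)$. It
defines a $1$-motive $[\ZZ\to J]$, and hence a mixed extension $\sN_s$.

\begin{prop}\label{prop:NT}
We have $\pairing_{\deg}=\pm\pairing_\NT$ on $A(K)\times A^\vee(K)$.
\end{prop}

\begin{proof}
By bilinearity we may take $P$ and $Q$ as above. We show that
$\lambda_w(\sN_s)=\ord_w(s)$. By (\ref{eqn:kummer}) we may assume that $s$
generates $\sL$ at $w$, so that $s\in J^\natural(\OO_w)$. The $1$-motive
$[\ZZ\to J^\natural]$ then has good reduction, and its Dieudonn\'e module
maps to $\sN_s$. This provides a lift of $X$ in $D_w(\sN_s)[1]$ which is
killed by $N$. Hence $\lambda_w=0$.
\end{proof}

Now suppose that $A$ is \emph{ordinary} at $v$, meaning that its formal group
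$\widehat A$ is of multiplicative type. Then $\DD(\widehat A)$ has slope $-1$
and $\sM/\DD(\widehat A)$ has slope $0$, so $\Sigma=D_v(\widehat A)$ is a
splitting. The restriction of the Poincar\'e biextension to
$\widehat A\times\widehat{A^\vee}$ has a canonical
trivialization~\cite{MT83}. If $P$ and $Q$ reduce to zero at $v$, it gives a
generator $s_v$ of $\sL\otimes\OO_v$. The class group of $K$ is finite, so
after replacing $P$ by a multiple we can choose $s$ with divisor in
$\ZZ\fd$. The Mazur-Tate pairing of $P$ and $Q$ is then
$s/s_v\in K_v^\times/\FF_q^\times$, up to inversion.

\begin{prop}\label{prop:MT}
In this situation $\pair{P}{Q}_\Sigma=\log[s/s_v]$.
\end{prop}

\begin{proof}
The extension $\sN_s$ is normalized, by the previous proof. By
(\ref{eqn:kummer}) it suffices to show that $H_\Sigma=0$ for the local
extension $\sN_{s_v}$. The trivialization gives a section
$j\colon\widehat A\to\widehat J$ with $j(P)=s_v$. So the Dieudonn\'e module of
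$[\ZZ\to\widehat A]$, which has $N=0$, maps to $\sN_{s_v}$. It follows that
$\Fil^0\sN_{s_v}$ contains a vector $x+j(m)$, where $x$ is the lift of
Lemma~\ref{lem:split} and $m\in\Sigma\otimes\BB$.

It remains to see that $j(\Sigma)$ lies in the summand $D_v(\sM)$. The dual
of $J$ is $[\ZZ\to A^\vee]$. By uniqueness in Lemma~\ref{lem:split}, this
summand is the annihilator of the $\varphi$-fixed lift of $1\in\ZZ$ in
$D_v([\ZZ\to\widehat{A^\vee}])$. As $j$ comes from a trivialization of the
formal biextension, $j(\widehat A)$ is orthogonal to
$[\ZZ\to\widehat{A^\vee}]$ under the Weil pairing.
\end{proof}

For an elliptic curve, the sigma function is an explicit form of the
canonical trivialization~\cite{MT91}. The pairing of~\cite{Pap00} is attached
to an elliptic curve $E$ over a finite separable extension $K_1/k$, ordinary
above a place $v$ of $k$. It is the norm to $k_v$ of the Mazur-Tate pairings
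at the places above $v$, raised to the power $\pm1/[K_1:k]$. To express it in
our terms, take for $K$ a sufficiently large Galois extension of $k$, extend
$v$ to $K$, and let $\fd$ be the polar divisor of $T$. Put
$A=\prod_\tau E^\tau$, where $\tau$ runs over the $k$-embeddings of $K_1$ in
$K$. Proposition~\ref{prop:MT} gives
\begin{equation}\label{eqn:pap}
  [K_1:k]\,\log\bigl[\pair{P}{Q}_v\bigr]
  =\pm\pair{(\tau P)_\tau}{(\tau Q)_\tau}_\Sigma .
\end{equation}

\section{Non-degeneracy of the heights}\label{sec:nondeg}

We call $\sM$ \emph{symplectic} if it is equipped with a perfect alternating
pairing $\psi\colon\sM\otimes\sM\to\one(1)$. We then identify $S(\sM^*)$ with
$S(\sM)$.

\begin{thm}\label{thm:main}
Let $\sM$ be pure of weight $-1$, and let $\Sigma$ be any splitting at~$v$.
\begin{enumerate}
\item For all finite families $x_i\in S(\sM)$ and $y_j\in S(\sM^*)$,
$$
  \operatorname{rank}\bigl(\pair{x_i}{y_j}_\Sigma\bigr)\ge
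  \operatorname{rank}\bigl(\pair{x_i}{y_j}_{\deg}\bigr).
$$
\item Suppose that $\sM$ is absolutely irreducible and symplectic, and let
$x_1,\dots,x_r\in S(\sM)$ be linearly independent. Then the elements
$\pair{x_i}{x_j}_\Sigma$ with $i\le j$ are algebraically independent over
$\Qpb$, and $\det(\pair{x_i}{x_j}_\Sigma)\ne0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:ab}
Let $A/K$ be an abelian variety, with any Newton polygon at $v$, and let
$\Sigma$ be any splitting.
\begin{enumerate}
\item If $P_1,\dots,P_r\in A(K)$ are linearly independent and $\theta$ is a
polarization, then $\det(\pair{P_i}{\theta P_j}_\Sigma)\ne0$.
\item If $A$ is a non-isotrivial elliptic curve, then
Theorem~\ref{thm:main}(b) applies to the whole of $S(\DD(A))$, which contains
$A(K)\otimes\QQ_p$.
\item Whenever the pairing $\pairing_v$ of~\cite{Pap00} is defined, we have
$\det\bigl(\log[\pair{P_i}{P_j}_v]\bigr)\ne0$ for all linearly independent
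points $P_1,\dots,P_r$.
\end{enumerate}
\end{cor}

Part (a) concerns an arbitrary independent set of points, so nothing was lost
when we extended $K$ in Section~\ref{sec:iso}. Part (c) shows that the
determinant of $\pairing_v$ is non-zero in the $r$-th symmetric power of the
group of values, which answers the question raised in~\cite[\S8]{Pap00}.

The proof requires three lemmas. Let $\sN$ be any mixed extension, let $\fg$
be the Lie algebra of $G=G(\sN)$, and put
$$
  \fz=\fg\cap\Hom(X,Y^\vee).
$$
All these spaces are taken over $\Qpb$. The space $\fz$ does not depend on the
fiber functor, because an isomorphism of fiber functors is the identity on
constant objects. If $c\in\fz$, then $1+c=\exp(c)\in G$.

\begin{lem}\label{lem:transl}
A polynomial over $\Qpb$ which vanishes at
$H_\Sigma\in\Hom(X,Y^\vee)\otimes\BB$ also vanishes at $H_\Sigma+c$ for every
$c\in\fz$.
\end{lem}

\begin{proof}
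Formula (\ref{eqn:H}) defines a morphism $\eta$ to $\Hom(X,Y^\vee)$ from the
open set of subspaces of $D_v(\sN)$ complementary to $\Sigma\oplus Y^\vee$.
This open set is stable under $1+c$, and $\eta\circ(1+c)=\eta+c$. By
Theorem~\ref{thm:period}, the point $(1+c)\Fil^0\sN$ lies in the Zariski
closure of $\Fil^0\sN$.
\end{proof}

We now produce elements of $\fz$. Fix a place $w$, and use the fiber functor
$D_w$ with the splitting of Lemma~\ref{lem:split}. Put
$$
  \fh_1=\Hom(X,D_w(\sM))\oplus\Hom(D_w(\sM),Y^\vee),\qquad
  \fh=\fh_1\oplus\Hom(X,Y^\vee).
$$
Then $G\subset\exp(\fh)\rtimes G(\sM)$, and $G$ maps onto the reductive group
$G(\sM)$. Let $\fu=\fg\cap\fh$ be the Lie algebra of the kernel. We write
$h\mapsto\bar h$ for the projection $\fh\to\fh_1$.

\begin{lem}\label{lem:lambda}
For every place $w$ we have $\lambda_w\in\fz$. In particular,
$\pairing_{\deg}$ lies in~$\fz$.
\end{lem}

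\begin{proof}
We know that $N=N_\sM+\lambda_w$ lies in $\fg$, so it is enough to show that
$N_\sM\in\fg$. By the existence and conjugacy of Levi subgroups, $G$ contains
$e^hG(\sM)e^{-h}$ for some $h\in\fh$. Hence $e^hN_\sM e^{-h}\in\fg$.
Subtracting $N$, we find $[\bar h,N_\sM]\in\bar\fu$.

Since $G(\sM)$ is reductive, the submodule $\bar\fu$ is a direct summand of
$\fh_1$. So $[\bar h,N_\sM]=[\bar u,N_\sM]$ for some $u\in\fu$. Write
$e^{-u}e^h=e^{h'}$. The component $\bar h-\bar u$ of $h'$ commutes with
$N_\sM$, and so does every element of $\Hom(X,Y^\vee)$. Therefore
$$
  N_\sM=e^{h'}N_\sM e^{-h'}=e^{-u}\bigl(e^hN_\sM e^{-h}\bigr)e^{u}\in\fg .
$$
\end{proof}

The next lemma is a commutator calculation of a kind familiar from the Kummer
theory of $1$-motives, cf.~\cite{Rib87}.

\begin{lem}\label{lem:sym}
Suppose that $\sM$ is absolutely irreducible and symplectic, and that $X=Y$
is a subspace of $S(\sM)$. Then $\fz$ contains every symmetric bilinear form
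on~$X$.
\end{lem}

\begin{proof}
Put $D=D_w(\sM)$. For $u\in\fu$, let $a_u\in\Hom(X,D)$ be its first
component. The maps $a_u$ form a $G(\sM)$-submodule of $\Hom(X,D)$. As $D$ is
irreducible, this submodule is $\Hom(X/X_0,D)$ for a subspace $X_0\subset X$.
The group $G$ acts on the extension of $X_0$ by $D$ through $G(\sM)$, so this
extension splits. Thus $X_0$ maps to zero in $H^1(\sM)\otimes\Qpb$. But
$\varphi$-fixed vectors which are independent over $\QQ_p$ remain independent
over $\QQ_q$, and so $X_0=0$. Hence every linear map $X\to D$ is of the form
$a_u$.

The extension $\sN'$ is dual to $\sN/Y^\vee(1)$. So, up to a fixed sign, the
component $D\to Y^\vee$ of $u$ is $m\mapsto\psi(m,a_u(\cdot))$. It follows
that $[u,u']\in\fz$ is the bilinear form
$$
  (x,y)\mapsto\pm\bigl(\psi(a_{u'}x,a_uy)-\psi(a_ux,a_{u'}y)\bigr).
$$
Take $a_u=\ell\otimes e$ and $a_{u'}=\ell\otimes e'$, with $\ell\in X^\vee$
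and $\psi(e',e)=1$. We obtain $\pm2\,\ell(x)\ell(y)$, and such forms span the
symmetric forms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ and $Y$ have bases indexed by the given classes, and let $\sN$ be
normalized. Suppose that a minor of $H_\Sigma$ vanishes, and let $c\in\fz$. By
Lemma~\ref{lem:transl}, the same minor of $H_\Sigma+zc$ vanishes for all
$z\in\Qpb$. Looking at the top coefficient in $z$, we see that the same minor
of $c$ vanishes. Thus
$$
  \operatorname{rank}H_\Sigma\ge\operatorname{rank}c
  \qquad\text{for all $c\in\fz$.}
$$
With Lemma~\ref{lem:lambda} this proves (a), and with Lemma~\ref{lem:sym} it
proves that the determinant in (b) is non-zero.

Finally, suppose that a polynomial in the entries with $i\le j$ vanishes at
$H_\Sigma$. By Lemmas~\ref{lem:transl} and~\ref{lem:sym}, it still vanishes
when these entries are translated by arbitrary elements of $\Qpb$. So it is
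the zero polynomial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ab}]
The matrix $(\pair{P_i}{\theta P_j}_\NT)$ is definite, so (a) follows from
Proposition~\ref{prop:NT} and Theorem~\ref{thm:main}(a). Part (c) follows
from (a) and (\ref{eqn:pap}). In (b), the group $G(\sM)$ is a reductive
subgroup of $\mathrm{SL}_2$. At a place of multiplicative reduction we have
$N\ne0$, by (\ref{eqn:kummer}) applied to the Tate parameter. Hence
$G(\sM)=\mathrm{SL}_2$. The map $A(K)\otimes\QQ_p\to S(\sM)$ is injective by
Proposition~\ref{prop:NT}.
\end{proof}

\section{Universal norms}\label{sec:norm}

We now drop the assumptions of Section~\ref{sec:iso}. Let $v$ and $\infty$ be
any two distinct places of $K$. The \emph{Carlitz-Hayes tower} is the maximal
abelian extension $L/K$ which is unramified outside $v$ and in which $\infty$
splits completely. We write it as an increasing union of finite extensions
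$L_n$. Let $\OO$ be the ring of functions regular outside $v$ and $\infty$. By
class field theory, the decomposition group at $v$ is
$K_v^\times/\OO^\times$, and it contains the $1$-units as an open subgroup.

\begin{thm}\label{thm:norm}
Let $A/K$ be any abelian variety. If $P\in A(K)\otimes\ZZ_p$ is a norm from
$A(L_n)\otimes\ZZ_p$ for every $n$, then $P$ is torsion.
\end{thm}

For $K=k$, the field $L$ is the real subfield of the $v$-power Carlitz
cyclotomic tower. Since the theorem has no hypothesis on the reduction, it
applies to Weil restrictions. It therefore also covers the compositum of that
tower with any finite separable extension of $k$, which is the setting
of~\cite{Pap00}.

We need two lemmas. The first is a characteristic $p$ counterpart of
Schneider's theorem on universal norms in formal groups~\cite{Sch87}.

\begin{lem}\label{lem:formal}
Let $F_0$ be a local field of characteristic $p$. Let $F_\infty/F_0$ be an
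abelian extension with finite residue extension, whose group $\Gamma$ has
$\Gamma/\Gamma^p$ infinite. Let $\sH$ be a $p$-divisible formal group over
$\OO_{F_0}$ whose special fiber has no multiplicative part. Then the only
universal norm in $\sH(\OO_{F_0})$ is zero.
\end{lem}

\begin{proof}
Let $\nu$ be the valuation normalized on $F_0$. For a point $z$ of $\sH$, let
$\nu(z)$ be the least valuation of its coordinates. Choose $m$ so that the
$m$-th Verschiebung of the special fiber has zero differential. Then
$[p^m]$ is given by series in the $p^m$-th powers of the coordinates, and
modulo the maximal ideal by series in their $p^{m+1}$-th powers. So
$$
  \nu([p^m]z)\ge\min\{p^{m+1}\nu(z),\,1+p^m\nu(z)\}.
$$
Fix $j\ge1$, and suppose that $\nu(z)\ge p^{-mj}$. Induction gives
$\nu([p^{mi}]z)\ge(i+1)p^{m(i-j)}$ for $0\le i\le j$. In particular,
$\nu([p^{mj}]z)>j$.

By local class field theory, the upper ramification subgroup of $\Gamma$ at
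level $jp^{mj}$ is open. Its image in $\Gamma/\Gamma^p$ is infinite, so it
maps onto the Galois group of some layer $F_1/F_0$ of degree $p^{mj}$. Each
$\sigma\in\Gal(F_1/F_0)$ then satisfies $\nu(\sigma a-a)\ge j$ for all
$a\in\OO_{F_1}$. Hence the norm of any $z\in\sH(\OO_{F_1})$ agrees with
$[p^{mj}]z$ modulo elements of valuation at least $j$. A universal norm
therefore has valuation at least $j$ for every~$j$.
\end{proof}

\begin{lem}\label{lem:crit}
In the setting of Section~\ref{sec:can}, let $\sN$ be a mixed extension with
$X=Y=\QQ_p$, attached to classes $x$ and $y$. Suppose that at $v$ there is a
$(\varphi,\nabla)$-submodule $\sT\subset\sN\otimes\sE^\dagger$ which meets
$\one(1)$ trivially and maps onto $\one$ with a kernel of negative slopes.
Then $\pair{x}{y}_{\deg}=0$.
\end{lem}

\begin{proof}
The space $\Fil^0\sT$ is a line, spanned by a vector $e$ with non-zero image
in $X\otimes\BB$. So $\Fil^0\sN$ meets $D_v(\sT)\otimes\BB$ non-trivially,
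which is a closed condition on the Grassmannian. Let $c\in\fz$. By
Theorem~\ref{thm:period}, there is a non-zero $e'\in D_v(\sT)\otimes\BB$ with
$(1+c)e'\in\Fil^0\sN$.

The module $\sT$ embeds in $\sN/\one(1)$, on which $c$ acts as zero. By the
exactness of $\Fil^0$, the vector $e'$ lies in $\Fil^0\sT$, and we may take
$e'=e$. Then $ce$ lies in $\Fil^0\one(1)=0$, and so $c=0$. Thus $\fz=0$, and
Lemma~\ref{lem:lambda} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $Q\in A^\vee(K)$ lie in the identity component of the N\'eron model. It
suffices to prove that $\pair{P}{Q}_\NT=0$ for every such $Q$. We may replace
$P$ by a non-zero multiple at any stage.

The point $Q$ defines an extension $J$ of the N\'eron model of $A$ by
$\Gm$~\cite[VIII.7.1]{SGA7}. Since $\operatorname{Pic}\OO$ is finite, we may
assume that $P$ lifts to $\tilde P\in J(\OO)\otimes\ZZ_p$. For the group of
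points of a semi-abelian variety over a local field, we denote the pro-$p$
completion by a superscript $\wedge$. Such a group is an extension of a
finitely generated group by a profinite one, and completion is exact on these
groups.

We first show that the image of $\tilde P$ in $J(K_v)^\wedge$ is a local
universal norm. Let $P_n\in A(L_n)$, and let $s\in J(\OO)$ lift its norm.
Choose a lift $s_n\in J(L_n)$ of $P_n$. Then $s$ differs from the norm of
$s_n$ by some $f\in K^\times$. Let $w\ne v,\infty$. Since $L_n/K$ is
unramified at $w$, the point $P_n$ has integral lifts at the places above $w$.
So $f$ is a unit times a local norm at $w$, and hence a local norm. It is also
a local norm at $\infty$. By reciprocity, $f$ is a local norm at $v$, and
therefore so is $s$. The pairs $(P_n,s)$ form a fiber product, whose formation
commutes with $\otimes\,\ZZ_p$. So the conclusion extends to~$\tilde P$.

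Next choose a finite Galois extension $K'/K$ over which $A$ is semistable,
with split reduction at a place $v'\mid v$ of degree one. Put $F_0=K'_{v'}$,
$F_n=F_0L_n$ and $\Delta=\Gal(F_0/K_v)$. The norm from the completion of $L_n$
to $K_v$ is a sum of automorphisms followed by the norm to its intersection
with $F_0$. So $\tilde P$ is also a norm from each $F_n$ to $F_0$. Let
$$
  0\to T_0\to J^\natural\to B\to0
$$
be the Raynaud extension over $F_0$. Here $B$ is an abelian scheme, and $T_0$
is a split torus containing $\Gm$. The maps $J^\natural(F_n)\to J(F_n)$ are
surjective. By compactness there is a norm-compatible sequence
$g_n\in J^\natural(F_n)^\wedge$ such that $g_0$ maps to~$\tilde P$.

The residue fields of the $F_n$ are bounded. After passing to a multiple, we
may therefore assume that the image of every $g_n$ lies in the formal group
$\widehat B$. Let $B^\mu\subset\widehat B$ be the maximal $p$-divisible
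subgroup of multiplicative type over $\OO_{F_0}$. By Lemma~\ref{lem:formal},
applied to $\widehat B/B^\mu$ over each $F_n$, the image of $g_n$ lies in
$B^\mu$.

The inverse image of $B^\mu$ in the formal group of $J^\natural$ is of
multiplicative type. Frobenius acts trivially on the characters of $T_0$. By
Weil's theorem it does not have the eigenvalue $1$ on the characters of
$B^\mu$. So multiplication by some power of $p$ on $B^\mu$ lifts uniquely to a
homomorphism $j\colon B^\mu\to J^\natural$, and $j$ commutes with $\Delta$.
Choose also a $\Delta$-stable subtorus $T_1$ such that $T_1\times\Gm\to T_0$
is an isogeny. Passing once more to a multiple, we can decompose the sequence
$(g_n)$ into three norm-compatible sequences. In particular,
$$
  g_0=j(b)+\tau+u,\qquad b\in B^\mu(\OO_{F_0}),\quad
  \tau\in T_1(F_0)^\wedge,\quad u\in(F_0^\times)^\wedge,
$$
where $u$ is a universal norm.

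We sum this equation over $\Delta$. This multiplies $\tilde P$ by $|\Delta|$
and replaces $u$ by its norm to $K_v$. That norm has trivial Artin symbol in
$L$, so it lies in $\OO^\times\otimes\ZZ_p$. After changing the lift
$\tilde P$ by this global unit, we may assume that $u=0$.

Finally, write $\tilde P$ as a $\ZZ_p$-linear combination of points of
$J(\OO)$. Pulling back the Dieudonn\'e module of the resulting $1$-motive, we
obtain a mixed extension $\sN$ over $K'$ attached to $P$ and $Q$. At $v'$ it
is determined by the image of $\tilde P$ in $J(F_0)^\wedge$. The pair
$(b,\tau)$ defines an extension $\sT$ of $\one$ by $\DD(B^\mu\times T_1)$,
which has slope $-1$. This extension is defined over $\sE^\dagger$, being
built from a $p$-divisible group over $\OO_{F_0}$ and from Kummer extensions.
It embeds in $\sN\otimes\sE^\dagger$ and meets $\one(1)$ trivially. By
Lemma~\ref{lem:crit} and Proposition~\ref{prop:NT}, we have
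$\pair{P}{Q}_\NT=0$.
\end{proof}

\section{An example}

Papanikolas~\cite[\S9]{Pap00} computed heights on the curve
$$
  E\colon\ y^2=x^3+(T^2-1)x^2+(T-1)^2(T^2-T-1)^2
$$
over $\FF_3(T)$, which has the independent points
$$
  P=\bigl(0,(T-1)(T^2-T-1)\bigr),\qquad Q=(T^2-T,\,T^2-1).
$$
At the ordinary place $T=0$ he found numerically that both have non-trivial
height, although his hypothesis fails for $30P$. By
Corollary~\ref{cor:ab}(b), at every finite ordinary place the three values
$\pair{P}{P}_v$, $\pair{P}{Q}_v$ and $\pair{Q}{Q}_v$ are multiplicatively
independent over $\ZZ_3$.

The $j$-invariant of $E$ is
$$
  j=-\frac{(T+1)^3(T-1)}{(T^2-T-1)^2},
$$
so $E$ has potentially supersingular reduction at $T=\pm1$. Let $v$ lie above
one of these places, in a field over which $E$ is semistable. The group
$\mathrm{SL}_2$ fixes no line in the plane $D_v(\DD(E))$. By
Theorem~\ref{thm:period}, the line $\Fil^0$ is not defined over
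$\overline{\QQ}_3$. Hence every line $\Sigma$ is a splitting, and in
particular so is each eigenline of Frobenius. For every such line, the heights
$\pair{P}{P}_\Sigma$, $\pair{P}{Q}_\Sigma$ and $\pair{Q}{Q}_\Sigma$ are
algebraically independent, and the regulator of $P$ and $Q$ is non-zero.

\end{document}
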